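\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ep}{\varepsilon}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Tors}{Tors}
\DeclareMathOperator{\cl}{cl}

\title[Oriented cobordism classes of hyperbolic manifolds]{The oriented cobordism classes of closed hyperbolic manifolds}
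\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that an oriented cobordism class of dimension $n\geq 2$ contains a closed connected hyperbolic manifold if and only if it is a torsion class. Consequently, a closed orientable hyperbolic $n$-manifold which is not a boundary exists exactly when $n=5$, or $n\geq 9$ and $n\neq 12$. The manifolds are built by repeated geodesic embedding and regluing from an arithmetic manifold of odd Euler characteristic, and their classes are read off from the fixed points of elementary abelian $2$-groups. A class of dimension $5$ is among those that need a separate construction, which uses a free involution.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{intro}

The purpose of this paper is to determine which oriented cobordism classes contain a closed manifold of constant curvature $-1$. Let $\Omega_n$ be the oriented cobordism group, and let $\mathcal H_n$ be the set of closed connected oriented hyperbolic $n$-manifolds, where $n\geq2$. The Pontryagin forms of a metric of constant curvature vanish. Taking the cobordism class therefore gives a map
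\begin{equation}\label{map}
\mathcal H_n\longrightarrow \Tors\Omega_n
\end{equation}
to the torsion subgroup \cite{thom}. The target is an elementary abelian $2$-group, detected by Stiefel--Whitney numbers \cite{wall}. It is first nonzero for $n=5$, and its rank tends to infinity with $n$. We prove that \eqref{map} is surjective for every $n$ (Theorem \ref{main}).

The analogous problem has been solved for neighbouring classes of manifolds. Hamrick and Royster \cite{hr} showed that every closed flat manifold bounds. Ontaneda \cite{ont}, building on the hyperbolization of Charney and Davis \cite{cd}, showed that every cobordism class contains manifolds with curvature arbitrarily close to $-1$. In constant curvature, characteristic classes are harder to produce, since they all vanish on a suitable finite cover \cite{sul}. Martelli, Riolo and Slavich \cite{mrs} constructed closed orientable hyperbolic manifolds with $w_2\neq0$. The work closest to ours is that of Chen \cite{chen}, who found non-bounding closed hyperbolic manifolds in all dimensions $n\geq4$ with $n\not\equiv3\pmod 4$. His theorem concerns unoriented cobordism. We know of no earlier example of an orientable closed hyperbolic manifold that does not bound.

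We take from Chen the idea of combining fixed point formulas for involutions with the geodesic embeddings of Kolpakov, Reid and Slavich \cite{krs}. We apply it to a particular family of manifolds. An Euler characteristic computation over $\QQ(\sqrt5)$ gives, for each odd $m\geq 3$, an oriented hyperbolic $m$-manifold with an action of $(\ZZ/2)^m$ whose fixed points agree modulo $2$ with those of $\RP^m$ (Theorem \ref{seed}). Embedding it as a hypersurface, cutting and regluing has the same effect on fixed points as forming a bundle over a circle. This step can be iterated.

The remaining difficulty is topological. The group $\Tors\Omega_n$ is spanned by orientable iterated projective bundles, but our construction can imitate only one fiber of dimension greater than one. The natural relations which break a large fiber into smaller ones pass through non-orientable manifolds. We show that one can nevertheless reduce, within orientable manifolds, to the bundles that we can imitate and to $\RP^{n-2}$-bundles over $\RP^2$ (Theorem \ref{reduction}). For the latter we use a free involution of the hyperbolic model of $\RP^{n-2}$, which allows us to leave out one of the three fixed points of $\RP^2$. The generator of $\Omega_5$ arises in this way.

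Our construction relies on subgroup separability and gives no bound on volumes. The last step joins pieces which may come from different commensurability classes, so we do not assert that the connected representatives are arithmetic. Spin and framed cobordism are not treated here.

Section \ref{prelim} collects the results that we quote. Section \ref{towers} encodes iterated projective bundles by towers of vectors over $\FF_2$ and shows that they span the torsion. Section \ref{red} reduces towers to two shapes. The hyperbolic model of $\RP^m$ is constructed in Section \ref{model}, and Section \ref{emb} contains two embedding results. In Section \ref{real} we prove the main theorem, list the dimensions of non-bounding examples, and work out dimension $5$.

\section{Preliminaries}\label{prelim}

In this section, we fix notation and state the known results that will be used. Manifolds are smooth and need not be connected.

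\subsection{Cobordism}\label{cob}
Let $\fN_*$ be the unoriented cobordism ring. We write $[M]$ for the class of $M$ in $\fN_*$. By Thom \cite{thom}, $\fN_*$ is a polynomial ring over $\FF_2$ with one generator in each degree $j\neq 2^i-1$. A $j$-manifold may be taken as the generator, and is then called indecomposable, exactly when its power sum number $s_j$ is nonzero.

Let $\partial_1:\fN_{n+1}\to\fN_n$ send $M$ to a hypersurface dual to $w_1(M)$. Let $\cW\subset\fN_*$ consist of the classes of manifolds whose $w_1$ is the reduction of an integral class.

\begin{thm}[Wall \cite{wall}]\label{wallthm}
The map $\Tors\Omega_n\to\fN_n$ is injective, with image $\partial_1\cW_{n+1}$. The subring $\cW$ is polynomial on the classes $[\RP^{2^i}]^2=[\mathbb{CP}^{2^i}]$, $i\geq1$, and on one generator in each degree not of the form $2^i$ or $2^i-1$.
\end{thm}

We also use the basic relation of cutting and pasting \cite[Chapter 1]{kkno}. If $X$ and $X'$ are compact $n$-manifolds with the same boundary, and $\iota,\iota'$ are free involutions of that boundary, then the closed manifolds obtained by identification satisfy
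\begin{equation}\label{sk}
[X/\iota]+[X/\iota']=[X'/\iota]+[X'/\iota'].
\end{equation}

\subsection{Fixed points}
Let an elementary abelian $2$-group $V$ act on a closed manifold $M$. The \emph{fixed data} of $M$ is the unoriented bordism class of the fixed set $M^V$ together with its equivariant normal bundle.

\begin{thm}[Conner--Floyd \cite{cf}, Stong \cite{st1}]\label{fixed}
Two closed $V$-manifolds of the same dimension with the same fixed data are equivariantly cobordant as unoriented manifolds.
\end{thm}

Suppose that $\dim M=\dim_{\FF_2}V=n$, and that at each fixed point some basis $v_1,\dots,v_n$ of $V$ acts on the tangent space by the $n$ coordinate reflections. We attach to that point the monomial $[v_1]\cdots[v_n]$ in the polynomial ring over $\FF_2$ on symbols $[v]$, $v\in V$. Let $z(M)$ be the sum of these monomials. It determines the fixed data, and hence the equivariant cobordism class of $M$.

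\subsection{Arithmetic hyperbolic manifolds}\label{arith}
Let $k=\QQ(\sqrt5)$, with ring of integers $\cO$. A quadratic form $q$ over $k$ of rank $d+1$ is \emph{admissible} if it has signature $(d,1)$ at the first real place and is positive definite at the second. Given an $\cO$-lattice $L$, the isometries of $q$ which preserve $L$ and each sheet of the hyperboloid form a cocompact lattice $\Gamma(q,L)$ in the isometry group of $\HH^d$. We call it a \emph{standard lattice}.

Let $A$ be a finite group. An \emph{arithmetic $A$-manifold} is a closed hyperbolic manifold $H$ with an isometric action of $A$ and an $A$-invariant, locally isometric orbifold covering $H\to\Gamma\bs\HH^d$, where $\Gamma$ is a standard lattice. Thus each component is $\Lambda_0\bs\HH^d$ with $\Lambda_0\subset\Gamma$, and the elements of $A$ preserving it lift to $\Gamma$. When $A$ is trivial we simply call $H$ arithmetic.

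Bergeron, Haglund and Wise \cite{bhw} proved that standard lattices are virtually compact special and that their convex cocompact subgroups are separable. These subgroups are again virtually compact special. They are therefore good, that is, they have the same cohomology with finite coefficients as their profinite completions (see \cite{mz}). The following consequence is in the spirit of \cite{krs}.

\begin{lm}\label{sep}
Let $\Sigma$ be a torsion-free convex cocompact subgroup of a standard lattice $\Gamma$, and let $Y\subset\Sigma\bs\HH^d$ be compact. For every sufficiently small normal subgroup $\Delta$ of finite index in $\Gamma$, the group $\Sigma\Delta$ is torsion-free and $Y$ embeds in $\Sigma\Delta\bs\HH^d$.
\end{lm}

\begin{proof}
To embed $Y$ we must exclude finitely many elements of $\Gamma\smallsetminus\Sigma$ from $\Sigma\Delta$, which separability permits. All subgroups of finite index in $\Sigma$ are separable in $\Gamma$, so the closure of $\Sigma$ in the profinite completion $\widehat\Gamma$ is $\widehat\Sigma$. By goodness, $\widehat\Sigma$ has finite cohomological dimension, so it is torsion-free. The nontrivial torsion elements of $\Gamma$ lie in finitely many conjugacy classes of $\widehat\Gamma$. These are compact and disjoint from $\widehat\Sigma$, and hence disjoint from $\Sigma\Delta$ for small $\Delta$.
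\end{proof}

\section{Towers}\label{towers}

In this section, we describe a family of orientable manifolds by linear algebra over $\FF_2$ and show that it spans the torsion.

\subsection{Definitions}
Let $V$ be an $n$-dimensional $\FF_2$-vector space with a nonzero linear form $\ep$. A vector $v$ is a \emph{color} if $\ep(v)=1$, and is \emph{even} otherwise. Angle brackets denote linear span.

Let $V'\subset V''$ be subspaces with $\dim V''/V'=d\geq1$. A \emph{block} from $V'$ to $V''$ is a list $C=(c_0,\dots,c_d)$ of colors in $V''$ whose images span $V''/V'$ and have sum zero there. Any $d$ of these images form a basis. We call $d$ the \emph{rank} of $C$, and say that $C$ is \emph{short} if $d=1$ and \emph{long} otherwise. Put
\[
\partial C=\sum_{i=0}^d\ \prod_{j\neq i}[c_j].
\]
A \emph{tower} $T=(C_1,\dots,C_r)$ in $V$ consists of a flag $0=V_0\subset\dots\subset V_r=V$ and blocks $C_i$ from $V_{i-1}$ to $V_i$. Its \emph{shape} is the list of ranks $(d_1,\dots,d_r)$, and we set
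\[
z(T)=\partial C_1\cdots\partial C_r .
\]
The colors in $C_1$ have sum zero, so $d_1$ is odd. If $d_1=1$, then $z(T)=0$. We may therefore always assume that $d_1\geq3$.

The group $\bigoplus_i\FF_2^{d_i+1}$ acts on $\prod_iS^{d_i}$ by changing signs of coordinates. The blocks define a surjection from this group to $V$, whose kernel $K$ acts freely. Put
\[
N(T)=\Big(\prod_i S^{d_i}\Big)\Big/K .
\]
This is a small cover of a product of simplices in the sense of \cite{dj}. It is orientable, because the elements of $K$ have even weight (cf.\ \cite{nn}). The group $V$ acts on it, and $z(N(T))=z(T)$.

Let $\cZ(V)$ be the span of the $z(T)$. By Theorem \ref{fixed}, there is a linear map
\[
\cl:\cZ(V)\longrightarrow\fN_n,\qquad z(T)\longmapsto[N(T)].
\]
It is invariant under the automorphisms of $(V,\ep)$.

\subsection{Towers span the torsion}
A \emph{split projective bundle} is the projectivization $P(L_0\oplus\dots\oplus L_m)$ of a sum of real line bundles. Every iterated split projective bundle over a point has the form $(\prod S^{d_i})/K$ above, except that the vectors in the blocks need not be colors. This follows by induction: each line bundle on the base comes from a character of its group $K$, and the new fiber supplies a new first block. If the total space is orientable, then $K$ consists of vectors of even weight, and the weight descends to a form $\ep$ equal to $1$ on all the blocks. Thus every orientable iterated split projective bundle is some $N(T)$.

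\begin{pro}\label{span}
The image of $\Tors\Omega_n$ in $\fN_n$ is contained in $\cl\cZ(V)$.
\end{pro}

\begin{proof}
Let $I\subset\fN_*$ be the ideal spanned by split projective bundles with fiber of odd dimension over arbitrary closed manifolds. On such a bundle, $w_1$ is pulled back from the base.

Let $j$ be of neither of the forms $2^i$, $2^i-1$. Consider the projectivization of the sum of the $t$ tautological line bundles on $\RP^{n_1}\times\dots\times\RP^{n_t}$, where $t\geq2$ and $\sum n_i+t-1=j$. Its number $s_j$ is $\sum_i\binom{j-1}{n_i}$ modulo $2$ \cite[Lemma 3.4]{st2}. The binary expansion of $j-1$ has a zero in some position $e\geq1$ below its leading digit. Take $(n_i)=(2^e,0,\dots,0)$ if $j$ is odd, and $(2^e,1,0,\dots,0)$ if $j$ is even. In both cases $t$ is even and $s_j=1$. Call this manifold $M_j$. The $M_j$ and the $\RP^{2^i}$ generate $\fN_*$, so iterated split projective bundles span $\fN_*$.

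Let $u$ generate $H^1(S^1;\FF_2)$, and let $y_j$ be the class of a hypersurface in $M_j\times S^1$ dual to $w_1(M_j)+u$. Its first Stiefel--Whitney class is $u$, so $y_j\in\cW$. The hypersurface can be pulled back from the product of the base with $S^1$, so $y_j\in I$. Moreover,
\[
s_j(y_j)=s_j(M_j)+(j+1)\,w_1^j[M_j]=1,
\]
since $w_1^j=0$. The $y_j$ and the $[\mathbb{CP}^{2^i}]$ are thus algebraically independent elements of $\cW$. By Theorem \ref{wallthm} and a comparison of degrees, they generate $\cW$. A monomial in them either lies in $I$ or is represented by an orientable manifold. Hence $\partial_1\cW\subset\partial_1I$.

Since $w_1$ comes from the base, $\partial_1I$ is spanned by orientable bundles $P(L_0\oplus\dots\oplus L_m)\to Y$ with $m$ odd. Orientability means that $L_0\simeq\det(TY)\otimes L_1\otimes\dots\otimes L_m$. The class of the total space therefore depends only on the bordism class of $(Y,L_1,\dots,L_m)$, and it does so additively. As an $\fN_*$-module, $\fN_*((\RP^\infty)^m)$ is generated by products of projective spaces \cite{cf}. We may thus take $Y$ to be an iterated split projective bundle, and the total space is then some $N(T)$.
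\end{proof}

\section{Reduction of towers}\label{red}

In this section, we prove the following statement.

\begin{thm}\label{reduction}
The group $\cl\cZ(V)$ is spanned by the classes $[N(T)]$, where $T$ has shape $(m,1,\dots,1)$ or $(m,2)$, with $m\geq3$ odd.
\end{thm}

The first shape includes $(m)$. For a subspace $U\subset V$ containing a color, let $\cZ_\ell(U)$ be the span of the $z(T)$ for towers in $U$ with at least $\ell$ short blocks. Let $\cG(U)$ be the span for towers of shape $(m,1,\dots,1)$, and put
\[
\cR_\ell(U)=\cZ_\ell(U)+\cG(U).
\]
If $S$ is the product of the $\partial C$ over $i$ successive short blocks leading from $U$ to $U'$, then
\begin{equation}\label{mult}
\cR_\ell(U)\,S\subset\cR_{\ell+i}(U').
\end{equation}

\subsection{Two identities}
Let $(c,B)$ be a long block from $V'$ to $V''$, and let $c'\equiv c\pmod{V'}$ be a color. Then
\begin{equation}\label{R}
\partial(c,B)+\partial(c',B)=\partial(c,c')\,\partial B .
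\end{equation}
Here $(c,c')$ is a short block from $V'$ to $V'+\langle c\rangle$, and $B$ is a block from there to $V''$. So the colors of a long block may be changed modulo the preceding subspace, at the cost of towers with more short blocks.

Next let $(A,B)$ be a block from $V'$ to $V''$, where the lists $A$ and $B$ have length at least two. Let $w$ be a color congruent modulo $V'$ to the sum of $A$. Such a color exists if $V'$ contains a color or if $A$ has odd length. Then
\begin{equation}\label{B}
\partial(A,B)=\partial(A,w)\,\partial B+\partial(B,w)\,\partial A,
\end{equation}
because the two terms $[w]\,\partial A\,\partial B$ on the right cancel. Here $(A,w)$ is a block from $V'$ to $V'+\langle A\rangle$ and $B$ is a block from there to $V''$. The same holds with $A$ and $B$ exchanged.

\begin{lm}\label{order}
Let $T$ be a tower in $V$ with exactly $\ell$ short blocks. Modulo $\cZ_{\ell+1}(V)$, we have $z(T)\equiv z(T')$, where $T'$ has the same first block and the same ranks up to order, and has its short blocks last.
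\end{lm}

\begin{proof}
Let $C_i$ be long, with $i>1$, and fix a color $c_*\in V_1$. Add to one color of $C_i$ whichever of $\sum C_i$ and $\sum C_i+c_*$ is even. This is allowed by \eqref{R}, and the new block has its sum in $V_1$. It can then be placed directly after $C_1$, which changes the flag but not the product $z$.
\end{proof}

\subsection{Long blocks}
A \emph{plane} is the list $P$ of the four colors of a $3$-dimensional subspace not contained in $\ker\ep$. It is a block from $0$ to $\langle P\rangle$. Its \emph{direction} is $\langle P\rangle\cap\ker\ep$. We shall use repeatedly that two subspaces of the same dimension have a common complement.

\begin{lm}\label{long}
Let $U$ contain a color and have dimension $d\geq3$. If $d$ is even or $d=3$, then $\cZ(U)=\cR_1(U)$. If $d\geq5$ is odd, then all towers of shape $(3,2,\dots,2)$ have the same class $\alpha_U$ in $\cZ(U)/\cR_1(U)$. This class spans the quotient, and it is also the class of a tower of shape $(d-2,2)$.
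\end{lm}

\begin{proof}
We first work modulo $\cZ_1(U)$. By \eqref{B} with $A$ of length $2$, a block of rank $e\geq3$ which is not the first may be replaced by blocks of ranks $2$ and $e-2$. By \eqref{B} with $A$ of length $3$, a first block of rank $m\geq5$ gives a sum of two terms, of shapes $(3,m-3)$ and $(m-2,2)$. So $\cZ(U)/\cZ_1(U)$ is spanned by towers of shape $(3,2,\dots,2)$. This proves the first assertion.

Let $d\geq5$ be odd. By \eqref{R}, the class of a tower of shape $(3,2,\dots,2)$ depends only on its flag. Let $1<i<r$, and let $V_i'/V_{i-1}$ be a complement of $V_i/V_{i-1}$ in $V_{i+1}/V_{i-1}$. A block from $V_{i-1}$ to $V'_i$ is also a block from $V_i$ to $V_{i+1}$, and the same holds with $V_i$ and $V_i'$ exchanged. Hence $V_i$ may be replaced by $V_i'$. Using a common complement, we may replace it by any intermediate subspace of the same dimension. Such changes connect all flags of this shape with the given $V_1$. The class modulo $\cZ_1(U)$ thus depends only on the first block $P$, and we denote it by $\alpha(P)$.

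Suppose that two planes $P=(A,w)$ and $P'=(A',w)$ share a color. Let $U^*/\langle w\rangle$ be a common complement of $\langle P\rangle/\langle w\rangle$ and $\langle P'\rangle/\langle w\rangle$ in $U/\langle w\rangle$. As $\dim U^*=d-2$ is odd, $U^*$ has a basis $B$ of colors with sum $w$. Then $(A,B)$ is a block from $0$ to $U$, so $\partial(A,B)\in\cG(U)$. Now \eqref{B} gives
\[
\alpha(P)\equiv\partial P\,\partial B\equiv\partial(B,w)\,\partial A\pmod{\cR_1(U)}.
\]
The last tower has shape $(d-2,2)$. By \eqref{R} we may replace $A$ by $A'$ in it, so $\alpha(P)\equiv\alpha(P')$. Finally, any two planes both meet a third.
\end{proof}

By \eqref{mult}, the product of $\alpha_U$ with $i$ short blocks is well defined modulo $\cR_{i+1}$. In the next three lemmas, $U$ contains a color and has odd dimension $d\geq5$.

\begin{lm}\label{move}
Let $D\subset U$ be a $2$-dimensional subspace containing a color. Let $S$ be the product attached to $i$ short blocks leading from $D$ to $D'$, where $U\cap D'=D$. If $U^*\cap D'=D$ and $U^*+D'=U+D'$, then
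\[
\alpha_US\equiv\alpha_{U^*}S\pmod{\cR_{i+1}(U+D')}.
\]
\end{lm}

\begin{proof}
Passing from $U$ to $U^*$ one basis vector at a time, we may assume that there is a plane $P$ with $D\subset\langle P\rangle\subset U\cap U^*$. Represent $\alpha_U$ by a tower of shape $(3,2,\dots,2)$ starting with $P$. In the product with $S$, the short blocks may be placed directly after $P$. By \eqref{R}, the colors of the blocks of rank $2$ can then be changed modulo $\langle P\rangle+D'$ so as to lie in $U^*$. Returning the short blocks to the end gives $\alpha_{U^*}S$.
\end{proof}

\subsection{Short blocks}
For a color $u$ and even vectors $h,h'$, write
\[
\delta(u;h)=[u]+[u+h],\qquad \delta(u;h,h')=\delta(u;h)+\delta(u+h';h).
\]
We have
\begin{equation}\label{cocycle}
\delta(u;h+h'')=\delta(u;h)+\delta(u+h;h'').
\end{equation}
The expression $\delta(u;h,h')$ is symmetric in $h$ and $h'$, satisfies the analogue of \eqref{cocycle} in each of them, and vanishes if they are linearly dependent.

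\begin{lm}\label{trans1}
Let $u\notin U$ be a color and let $h,h'\in U$ be even. Then
\[
\alpha_U\,\delta(u;h,h')\equiv0\pmod{\cR_2(U+\langle u\rangle)}.
\]
\end{lm}

\begin{proof}
Put $U_1=U+\langle u\rangle$. All congruences are modulo $\cR_2(U_1)$. For distinct colors $x,y\in U_1$, choose a hyperplane $U'\subset U_1$ which contains $x+y$ and a color but does not contain $x$. Define
\[
\{x,y\}=\alpha_{U'}\,\partial(x,y).
\]
Let $U''$ be a different choice. If $U'\cap U''$ contained no color, the three hyperplanes $U'$, $U''$ and $U_1\cap\ker\ep$ would cover $U_1$. But $x$ lies in none of them. So $U'\cap U''$ contains a color $c$, and Lemma \ref{move} with $D=\langle c,x+y\rangle$ shows that $\{x,y\}$ is well defined.

We may assume that $h,h'$ are independent. Let $Q=(q_1,q_2,q_3,q_4)$ be the plane $u+\langle h,h'\rangle$, and put $\theta(Q)=\alpha_U\,\delta(u;h,h')$. Then $\theta(Q)\equiv\{q_1,q_2\}+\{q_3,q_4\}$. Let $P=(p_1,p_2,p_3,p_4)$ be a plane in $U$ whose direction meets that of $Q$ trivially. Then $\langle P,Q\rangle$ has dimension $6$. Let $E$ be the product attached to a sequence, possibly empty, of blocks of rank $2$ leading from $\langle P,Q\rangle$ to $U_1$.

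Regard $Q$ as the second block and expand it by \eqref{B}, with $A=(q_1,q_2)$. Each of the two resulting towers has one short block, which we move to the end as in Lemma \ref{order}. We can do the same with $P$ and $Q$ exchanged. This gives
\[
\{q_1,q_2\}+\{q_3,q_4\}\equiv\partial P\,\partial Q\,E\equiv\{p_1,p_2\}+\{p_3,p_4\}.
\]
Since $\dim(U\cap\ker\ep)\geq4$, a single $P$ serves for any two planes $Q$ in $U_1\smallsetminus U$. So $\theta$ takes the same value on all these planes. By \eqref{cocycle}, applied with three independent even vectors, this value is twice itself. It is therefore zero.
\end{proof}

Fix a color $u_0\in U$ and a nonzero even vector $h_1\in U$. For colors $u_1,\dots,u_i$ which are independent modulo $U$, put $U_i=U+\langle u_1,\dots,u_i\rangle$ and
\begin{equation}\label{chain}
S_i=\delta(u_1;h_1)\prod_{j=2}^i\delta(u_j;u_0+u_{j-1}).
\end{equation}
We also put $U_0=U$ and $S_0=1$.

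\begin{lm}\label{trans}
Let $u\notin U_i$ be a color and let $h,h'\in U_i$ be even. Then
\[
\alpha_U\,S_i\,\delta(u;h)\equiv\alpha_U\,S_i\,\delta(u+h';h)\pmod{\cR_{i+2}(U_i+\langle u\rangle)}.
\]
\end{lm}

\begin{proof}
For $i=0$ this is Lemma \ref{trans1}. For $i\geq1$, the blocks of $S_i$ lead from $D=\langle u_0,h_1\rangle$ to $D'=D+\langle u_1,\dots,u_i\rangle$. We must show that $\alpha_US_i\,\delta(u;h,h')\equiv0$. The even vectors of $U_i$ map onto $U_i/D'$, which has dimension $d-2\geq3$. By \eqref{cocycle} we may thus assume that $h,h'$ are independent modulo $D'$. Lemma \ref{move} allows us to replace $U$ by a subspace $U^*$ containing $h$ and $h'$. Then $\alpha_{U^*}\delta(u;h,h')\equiv0$ by Lemma \ref{trans1}. The blocks of $S_i$ lead from $U^*+\langle u\rangle$ to $U_i+\langle u\rangle$, so \eqref{mult} finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{reduction}}
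By Lemma \ref{long}, it suffices to prove that $\cl\cZ_1(V)\subset\cl\cG(V)$. This follows by descending induction once we show that
\[
\cl\cZ_\ell(V)\subset\cl\cR_{\ell+1}(V)\qquad(\ell\geq1).
\]
By Lemmas \ref{order} and \ref{long}, we need only consider
\[
z=\alpha_U\prod_{i=1}^\ell\delta(u_i;h_i),
\]
where $\dim U\geq5$ is odd, $U_\ell=V$, and each $h_i\in U_{i-1}$ is even and nonzero. Fix a color $u_0\in U$.

For $i\geq2$, an even vector of $U_{i-2}$ is a sum of two even vectors of $U_{i-1}\smallsetminus U_{i-2}$. So by \eqref{cocycle} we may assume that $h_i\notin U_{i-2}$. For $i<\ell$, the color $u_i'=u_0+h_{i+1}$ then differs from $u_i$ by an even vector of $U_{i-1}$. Replace $u_1$ by $u_1'$, then $u_2$ by $u_2'$, and so on. At each step the preceding factors have the form \eqref{chain}, so Lemma \ref{trans} applies. After renaming, we have $z\equiv\alpha_US_\ell$ modulo $\cR_{\ell+1}(V)$.

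Now fix $u_0,\dots,u_\ell$ and let $h_1$ vary in $U^0=U\cap\ker\ep$. Let $f(h_1)$ be the class of $\cl(\alpha_US_\ell)$ modulo $\cl\cR_{\ell+1}(V)$. By \eqref{cocycle} and Lemma \ref{trans1}, $f$ is additive. Every automorphism of $U^0$ extends to an automorphism of $(V,\ep)$ fixing $u_0,\dots,u_\ell$, and this extension preserves $\alpha_U$ and $\cl$. Hence $f$ is constant on $U^0\smallsetminus\{0\}$. As $\dim U^0\geq2$, it follows that $f=0$. \qed

\section{A hyperbolic model of $\RP^m$}\label{model}

Let $B_N$ be the group of signed permutation matrices of size $N$. Fix an odd integer $m\geq3$, and put $A=B_{m+1}/\{\pm1\}$. The determinant is well defined on $A$. Let $V_1\subset A$ be the diagonal subgroup, with $\ep$ given by the determinant. The coordinate sign changes $c_0,\dots,c_m$ form a block $C$ from $0$ to $V_1$, and $z(\RP^m)=\partial C$. Let $J\in B_{m+1}$ be the direct sum of $(m+1)/2$ rotations through a right angle. Then $J^2=-1$ and $\det J=1$.

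\begin{thm}\label{seed}
There is an oriented arithmetic $A$-manifold $F$ of dimension $m$ such that
\begin{itemize}
\item[(i)] $A$ acts on the orientation through the determinant;
\item[(ii)] $z(F)=\partial C$ for the action of $V_1$;
\item[(iii)] $J$ acts as a free involution.
\end{itemize}
\end{thm}

\subsection{A manifold of odd Euler characteristic}
Choose an even integer $r$ with $2r>m$, and put $N=2r+1$. There is an admissible form $q$ of rank $N$ such that $G=\SO(q)$ is split at every finite place. Indeed, the even Clifford algebras of the real forms of signatures $(N-1,1)$ and $(N,0)$ are both split if $N\equiv1\pmod8$, and both non-split if $N\equiv5\pmod 8$. So the prescribed local invariants satisfy the product formula.

Choose a compact open subgroup $\prod_vK_v^0$ of $G(\mathbb A_f)$ with every $K^0_v$ hyperspecial. The prime $2$ is inert in $k$. Let $I_2\subset K_2^0$ be an Iwahori subgroup, and let $K_2$ be its normalizer in $G(k_2)$. Then
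\[
[K_2^0:I_2]=\prod_{i=1}^r\frac{4^{2i}-1}{3},\qquad [K_2:I_2]=2 .
\]
The second equality holds because $G$ is split and adjoint of type $B_r$ over $k_2$ \cite{im}. Let $\fp$ be a prime above $11$, so that $k_\fp=\QQ_{11}$. Let $K_\fp$ be the kernel of the reduction map $K_\fp^0\to\SO_N(\FF_{11})$. As $N$ is odd, we may identify the target with the special orthogonal group of the sum of $N$ squares. Put $K_v=K_v^0$ at the other places, and set
\[
M=G(k)\bs\big(\HH^{2r}\times G(\mathbb A_f)\big)\big/\prod_vK_v ,
\]
where $\HH^{2r}$ is the space of negative lines at the first real place. Since $K_\fp$ is torsion-free, $M$ is a closed hyperbolic manifold. The group $\SO_N(\FF_{11})$ acts on it by isometries.

\begin{lm}\label{odd}
The Euler characteristic of $M$ is odd.
\end{lm}

\begin{proof}
We use the Gauss--Bonnet formula of Harder \cite{harder}, in the form given by Gross \cite[Theorem 9.9]{gross}; see also \cite{bel} for these groups. The Tamagawa number of $G$ is $2$, and the formula says that the orbifold of level $\prod K_v^0$ has Euler characteristic $\pm2\prod_{i=1}^r\frac14\zeta_k(1-2i)$. Therefore
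\begin{equation}\label{euler}
\chi(M)=\pm\,11^{r^2}\,[K_2^0:I_2]\prod_{i=1}^r\frac{(11^{2i}-1)\,\zeta(1-2i)\,L(1-2i,\psi)}4,
\end{equation}
where $\psi$ is the quadratic character modulo $5$. We have $v_2(11^{2i}-1)=3+v_2(i)$. The theorem of von Staudt and Clausen gives $v_2(\zeta(1-2i))=-2-v_2(i)$. It remains to see that $v_2(L(1-2i,\psi))=1$.

The series
\[
\phi(X)=\sum_{a\geq1}\psi(a)X^a=\frac{X-X^3}{1+X+X^2+X^3+X^4}
\]
defines an element of $\ZZ_2[[X-1]]$, and hence a $\ZZ_2$-valued measure $\mu$ on $\ZZ_2$. Its moments are
\[
\int x^j\,d\mu=\Big(X\frac d{dX}\Big)^j\phi\,\Big|_{X=1}=L(-j,\psi).
\]
From $\phi(e^t)=-\frac25t+\frac13t^3+\cdots$ we get $L(-1,\psi)=-2/5$ and $L(-3,\psi)=2$. For odd $j\geq3$ we have $x^j\equiv x^3\pmod4$ on $\ZZ_2$, so $L(-j,\psi)\equiv2\pmod4$.
\end{proof}

\subsection{Proof of Theorem \ref{seed}}
Let $B_N$ act on $M$ through the homomorphism $g\mapsto\det(g)g$ to $\SO_N(\FF_{11})$, whose kernel is $\{\pm1\}$. A component of $M$ is $\Gamma_1\bs\HH^{2r}$, where $\Gamma_1$ is the kernel of reduction modulo $\fp$ on an arithmetic subgroup $\Gamma^0\subset G(k)$. The stabilizer of the component is the image of $\Gamma^0$. Hence a subgroup fixing a point of $M$ lifts isomorphically to a finite subgroup of $\Gamma^0$ which preserves a negative line $x$. The tangent space at that point is $\operatorname{Hom}(x,x^\perp)$. If the subgroup is an elementary abelian $2$-group, its characters on $k^N$ are the same as on $\FF_{11}^N$.

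Apply this to the diagonal subgroup $E$, generated by sign changes $c_0,\dots,c_{N-1}$. Its $N$ characters are distinct. At a fixed point, $x$ is the eigenline of the $i$-th character for some $i$, which we call the \emph{type} of the point. The $c_j$ with $j\neq i$ act on the tangent space as coordinate reflections. So $M^E$ is finite, and its cardinality is congruent to $\chi(M)$ modulo $2$. Permutation matrices permute the types transitively. By Lemma \ref{odd}, each type occurs an odd number of times.

Let $E'$ be generated by the $c_j$ with $j>m$. A lift of $E'$ has one eigenspace $D\subset k^N$ of dimension $m+1$, and its other eigenspaces are lines. So the components of $M^{E'}$ are totally geodesic, of dimension $m$ or $0$. Let $F'$ be the union of those of dimension $m$. The group $B_{m+1}\subset B_N$ acts on $F'$ through $A$. The fixed points of $V_1$ on $F'$ are the points of $M^E$ of type at most $m$. Some $A$-orbit $F$ of components of $F'$ contains an odd number of points of type $0$, and hence of each type at most $m$. This gives (ii).

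A component of $F$ is covered by the space of negative lines in an eigenspace $D$ as above, and $q|_D$ is admissible. Its deck transformations, and the lifts of the elements of $A$ preserving it, are given by maps $\pm\gamma|_D$ with $\gamma\in\Gamma^0$. They preserve a common $\cO$-lattice in $D$. Since $A$ is transitive on components, $F$ is an arithmetic $A$-manifold.

If $\gamma$ reduces to the image of $g\in B_{m+1}$, then $\det(\pm\gamma|_D)\equiv\det g\pmod\fp$, because $m+1$ is even. Both sides are $\pm1$, so they are equal. Thus each component of $F$ is orientable, and its stabilizer acts on its orientation through the determinant. Transporting an orientation by $A$ gives (i).

Finally, suppose that $J$ fixes a point of $F$. Lift the group generated by $J$ and $E'$. The lift of $J$ preserves the real line $x\subset D\otimes\RR$, while its square acts on $D$ as $-1$. This is impossible, which proves (iii). \qed

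\section{Geodesic embeddings}\label{emb}

In this section, we prove two consequences of Lemma \ref{sep}. The first is an equivariant form of the embedding theorem of \cite{krs} (cf.\ \cite{chen}). The second will be used to connect components.

\subsection{Equivariant embedding}

\begin{pro}\label{embed}
Let $H$ be an oriented arithmetic $A$-manifold, on whose orientation the finite group $A$ acts through a character. Then $H$ embeds equivariantly, as a two-sided totally geodesic hypersurface, in an oriented arithmetic $A$-manifold $W$. The group $A$ preserves the co-orientation of $H$ and acts on the orientation of $W$ through the same character. Every component of $W$ meets $H$.
\end{pro}

\begin{proof}
Let $H$ cover $\Gamma\bs\HH^d$, where $\Gamma=\Gamma(q,L)$. Put $\Gamma^+=\Gamma(q\oplus\langle1\rangle,L\oplus\cO e)$, so that $\Gamma$ is the stabilizer of the unit vector $e$. It suffices to treat one orbit of components. Let $H_0=\Lambda_0\bs\HH^d$ be a component, let $A_0$ be its stabilizer, and let $\Lambda\subset\Gamma$ be the group of lifts of $A_0$.

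By Lemma \ref{sep}, there is a normal subgroup $\Delta$ of finite index in $\Gamma^+$ such that $\Lambda_0\Delta$ is torsion-free and $\Delta\cap\Gamma\subset\Lambda_0$. We may assume that $\Delta$ is trivial modulo $3$, and hence preserves orientation. Put $W_0=\Lambda_0\Delta\bs\HH^{d+1}$.

Suppose that $\gamma\in\Lambda_0\Delta$ and that the hyperplanes orthogonal to $e$ and $\gamma e$ meet. Then $|(\gamma e,e)|\leq1$ at both real places. Since $(\gamma e,e)-1$ lies in $3\cO$ and has norm of absolute value at most $4$, it vanishes. Definiteness at the second place gives $\gamma e=e$, so $\gamma\in\Lambda_0$. Thus $H_0$ is embedded and two-sided in $W_0$. The group $\Lambda$ normalizes $\Lambda_0\Delta$ and fixes $e$, so $A_0$ acts on $W_0$ as required. Take $W=A\times_{A_0}W_0$.
\end{proof}

Cutting $W$ along $H$ gives a compact hyperbolic $A$-manifold $X(H)$. Its boundary is totally geodesic and consists of two copies $H^+$ and $H^-$ of $H$. Suppose that a closed manifold is formed from copies of $X(H)$ by gluing the copies of $H$ in pairs, using elements of $A$. Each gluing map is locally induced by an element of the group generated by $\Gamma$ and the reflection in $e$. This group lies in $\Gamma^+$, so the closed manifold again covers $\Gamma^+\bs\HH^{d+1}$.

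\subsection{Joining two hypersurfaces}

\begin{pro}\label{join}
Let $H,H'$ be connected orientable arithmetic manifolds of dimension $d\geq2$. There is a closed connected orientable hyperbolic manifold $W$ with $[W]=0$ which contains $H$ and $H'$ as disjoint totally geodesic hypersurfaces, such that $W\smallsetminus(H\cup H')$ is connected.
\end{pro}

\begin{proof}
Let $\Lambda,\Lambda'$ be the fundamental groups. Suppose first that they lie in a single standard lattice $\Gamma^+$ acting on $\HH^{d+1}$, each preserving a hyperplane and its two sides.

On one side of the hyperplane of $\Lambda$, choose small half-spaces $Y_1,Y_2$ all of whose $\Lambda$-translates have disjoint closures. Choose one such half-space $Y'$ for $\Lambda'$. The pairs of fixed points of loxodromic elements of $\Gamma^+$ are dense. So there are $g_1,g_2\in\Gamma^+$ such that $g_i$ maps the closure of the complement of $Y'$ into the interior of $Y_i$. By the Klein combination theorem \cite{maskit}, the groups $\Lambda$, $g_1\Lambda'g_1^{-1}$ and $g_2\Lambda'g_2^{-1}$ generate their free product, which is convex cocompact. Its quotient manifold contains $H$ and two copies of $H'$, all disjoint and all adjacent to one complementary region.

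By Lemma \ref{sep}, a compact connected neighbourhood of this configuration embeds in a closed orientable hyperbolic manifold. Cut that manifold along the three hypersurfaces, and let $Z$ be the piece adjacent to all of them. It has $b\geq3$ boundary components. Let $W$ be obtained from $\FF_2^b\times Z$ by identifying $(g,x)$ with $(g+e_i,x)$ for $x$ in the $i$-th boundary component. Then $W$ is orientable, and it bounds because it is a double. The graph of the $b$-cube stays connected when two edges are removed, so $W$ has the required property.

In general, diagonalize the forms $q,q'$ attached to $H,H'$. Rescale $q'$ by a totally positive element so that the two coefficients which are not totally positive agree. Changing the other coefficients one at a time gives admissible forms $q=q_0,\dots,q_d=q'$, such that $q_{i-1}$ and $q_i$ are subforms of one admissible form of rank $d+2$. Choose standard lattices $\Gamma_1,\dots,\Gamma_d$ for these larger forms, with $\Lambda\subset\Gamma_1$ and $\Lambda'\subset\Gamma_d$. For $0<i<d$, choose an orientable arithmetic manifold $H_i$ for $q_i$ whose group lies in both $\Gamma_i$ and $\Gamma_{i+1}$. Put $H_0=H$ and $H_d=H'$.

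The first case gives a manifold $W_i$ for each pair $(H_{i-1},H_i)$. For $0<i<d$, cut $W_i$ and $W_{i+1}$ along $H_i$ and reglue them crosswise. The result has the required connectedness. Its class is $\sum[W_i]=0$, by \eqref{sk} with $X'$ a union of cylinders.
\end{proof}

\section{Realization of torsion classes}\label{real}

In this section, we prove the main result and then discuss its consequences.

\begin{thm}\label{main}
Let $n\geq2$. A class in $\Omega_n$ contains a closed connected oriented hyperbolic manifold if and only if it is a torsion class.
\end{thm}

\subsection{Proof of Theorem \ref{main}}
We saw in Section \ref{intro} that the condition is necessary. The zero class is represented by any hyperbolic surface if $n=2$, and by a manifold from Proposition \ref{join} if $n\geq3$. Torsion classes are determined by their images in $\fN_n$. By Proposition \ref{span} and Theorem \ref{reduction}, there are two things to do. We must represent $[N(T)]$ by an orientable hyperbolic manifold for each of the two shapes, and we must make the union of such manifolds connected.

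In both cases, identify the first block of $T$ with the block $C$ of Section \ref{model}, and let $F$ be as in Theorem \ref{seed}.

\medskip
\textbf{Case I: $T$ has shape $(m,1,\dots,1)$.}
We construct oriented arithmetic $V_i$-manifolds $H_i$, on whose orientation $V_i$ acts through $\ep$, with
\[
z(H_i)=\partial C_1\cdots\partial C_i .
\]
Start with $H_1=F$. Given $H_i$, let $X=X(H_i)$ and write $C_{i+1}=(u,v)$. The induced manifold $V_{i+1}\times_{V_i}X$ consists of two copies of $X$. Let $H_{i+1}$ be its quotient by
\[
(g,x)\sim(g+u,x)\quad(x\in H_i^+),\qquad (g,x)\sim(g+v,x)\quad(x\in H_i^-).
\]
This is an arithmetic $V_{i+1}$-manifold. Orient $(g,X)$ by the sign $(-1)^{\ep(g)}$. Since $u$ and $v$ are colors, this orients $H_{i+1}$, and $V_{i+1}$ acts on the orientation through $\ep$.

The element $u$ exchanges the interiors of the two copies of $X$, so all fixed points lie on the two seams. It acts as the reflection in the first seam, and $v$ acts as the reflection in the second. The group $V_i$ acts trivially in the normal directions. Hence
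\[
z(H_{i+1})=z(H_i)\,([u]+[v]).
\]
The last manifold $H_r$ satisfies $z(H_r)=z(T)$, so $[H_r]=[N(T)]$ by Theorem \ref{fixed}.

\medskip
\textbf{Case II: $T$ has shape $(m,2)$.}
Write $C_2=(\tau_0,\tau_1,\tau_2)$, and put
\[
a=\tau_0+\tau_1+\tau_2\in V_1,\qquad \sigma=\tau_1+\tau_2,\qquad Q=\langle\tau_1,\tau_2\rangle .
\]
The vector $a$ is a color, so it reverses the orientation of $F$. Let $H$ be the quotient of $Q\times X(F)$ by
\[
(g,x)\sim(g+\tau_1,Jx)\quad(x\in F^+),\qquad (g,x)\sim(g+\sigma,ax)\quad(x\in F^-).
\]
This is an arithmetic $Q$-manifold, with $Q$ acting on the first factor. Orient the copy indexed by $g$ by $(-1)^{\ep(g)}$. The first gluing joins oppositely oriented copies by an orientation-preserving map. The second joins equally oriented copies by an orientation-reversing map. So $H$ is oriented, and $\tau_1,\tau_2$ reverse its orientation.

The involution $\tau_1$ is free because $J$ is free. The involution $\tau_2$ is free because it occurs in neither gluing. The fixed points of $\sigma$ lie on the two seams coming from $F^-$, which are exchanged by $\tau_1$ and by $\tau_2$. Each of these seams has a neighbourhood $F\times\RR$ on which $\sigma(x,y)=(ax,-y)$.

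Apply Proposition \ref{embed} to $H$, obtaining a closed manifold $W$ and the cut manifold $X(H)$. Let $M$ be the quotient of $X(H)$ by $\tau_1$ on $H^+$ and by $\tau_2$ on $H^-$. These are free orientation-reversing isometries, so $M$ is a closed orientable hyperbolic manifold. Let $M'$ be obtained in the same way from $H\times[0,1]$. Since $H\times S^1$ bounds, \eqref{sk} gives
\[
[M]+[W]=[M'].
\]
It remains to show that $[M']=[N(T)]$. We compare the fixed data of $Q$.

The group $Q$ acts on $M'$ through the factor $H$. Its fixed points lie in the ends $H/\tau_1$ and $H/\tau_2$. At the end $H/\tau_i$, they lie in an invariant open set $F\times\RR^2$, on which
\begin{equation}\label{local}
\tau_i(x,y,t)=(x,y,-t),\qquad\sigma(x,y,t)=(ax,-y,t).
\end{equation}

The manifold $N(T)$ is an $\RP^m$-bundle over $\RP^2$, and $Q$ has three fixed points on the base. Over a neighbourhood of each, the bundle is $\RP^m\times\RR^2$. The group $V_1$ acts on the first factor, and two of $\tau_0,\tau_1,\tau_2$ act as the coordinate reflections of the second. Since $\sigma=\tau_0+a$, the pairs $(\tau_0,\tau_1)$ and $(\tau_0,\tau_2)$ give the two actions \eqref{local}, with $\RP^m$ in place of $F$. The pair $(\tau_1,\tau_2)$ gives the fixed set $\RP^m$ with a product normal bundle. This contributes zero, because $m$ is odd and so $\RP^m$ bounds.

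By Theorems \ref{fixed} and \ref{seed}(ii), the involutions $(F,a)$ and $(\RP^m,a)$ are cobordant. They therefore have the same fixed data. It follows that $M'$ and $N(T)$ have the same fixed data for $Q$, and so $[M\sqcup W]=[N(T)]$.

\medskip
\textbf{Connectedness.}
Towers of shape $(n)$ can be omitted, since $\RP^n$ bounds for odd $n$. Every component of the other manifolds above is obtained by identifying the boundary of a compact hyperbolic manifold. That boundary is nonempty and totally geodesic, and its components are orientable and arithmetic.

Let $M_1,M_2$ be two such components, and choose boundary components $H,H'$ of the corresponding compact manifolds. Take $W$ as in Proposition \ref{join}, and cut it along $H$ and $H'$. Attach one of the two resulting copies of $H$ to the chosen boundary component, compatibly with the orientations. Use the other copy in its place when making the identifications that define $M_1$. Do the same with $H'$ and $M_2$. We obtain a closed connected oriented hyperbolic manifold. By \eqref{sk}, its class is $[M_1]+[M_2]+[W]=[M_1]+[M_2]$. It still contains the hypersurface $H$, so the procedure can be repeated until one component remains. \qed

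\subsection{Dimensions of non-bounding manifolds}

\begin{cor}
There is a closed orientable hyperbolic $n$-manifold which is not the boundary of a compact manifold if and only if $n=5$, or $n\geq9$ and $n\neq12$.
\end{cor}

\begin{proof}
By Theorems \ref{wallthm} and \ref{main}, such a manifold exists exactly when $\Tors\Omega_n\neq0$. By \cite{wall}, the dimensions $n\leq13$ with nonzero torsion are $5,9,10,11,13$, and $\Omega_{17}$ is a nonzero torsion group. Since $\fN_*$ is a domain, multiplication by the generator of $\Omega_5$ is injective on torsion. This gives all $n\geq14$.
\end{proof}

\subsection{An example}
Let $n=5$, so that $\Omega_5\simeq\ZZ/2$. Let $\lambda$ be the tautological line bundle on $\RP^2$. The manifold $P(\lambda\oplus\RR^3)$ is orientable and has $s_5=\binom42+3\equiv1\pmod 2$. It therefore generates $\Omega_5$, and it comes from a tower of shape $(3,2)$.

We may take $m=3$ and $r=2$ in Section \ref{model}. From $\zeta_k(-1)=1/30$ and $\zeta_k(-3)=1/60$, formula \eqref{euler} gives a hyperbolic $4$-manifold of Euler characteristic $11^4\cdot425\cdot61$. The $3$-manifold $F$ is a union of mirrors of a reflection of this manifold. Four copies of $X(F)$ form the $4$-manifold $H$ of Case II, which lies in a closed $5$-manifold $W$. Cutting $W$ along $H$ and closing the two sides by $\tau_1$ and $\tau_2$ changes its cobordism class.

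We thus obtain a closed orientable hyperbolic $5$-manifold with $w_2w_3\neq0$. By \cite{lmp}, its semicharacteristics over $\QQ$ and over $\FF_2$ are different.

\end{document}
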